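\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cA}{\mathcal{A}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{\textbf{Cosmic censorship without genericity in\\(2+1)-dimensional charged collapse}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the circularly symmetric collapse of a charged scalar field in $2+1$ dimensions with a negative cosmological constant. For every smooth asymptotically anti de Sitter data set with a regular center and no anti-trapped circles, we prove that the solution with a reflecting boundary has a future complete infinity. Thus weak cosmic censorship holds for any mass, charge and gauge coupling, with no exceptional data. The previous theorem concerned generic data for a neutral field. We also show that every in-going light ray reaches zero radius, so that collapse never produces an out-going Cauchy horizon of positive radius. Finally, a central singularity without nearby trapped circles is rigid: its past light cone determines the solution just outside that cone. Such singularities therefore have infinite codimension among smooth characteristic data.
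\end{abstract}

\tableofcontents

\section{Introduction}

Gravity in three dimensions has no local degrees of freedom, but with a negative cosmological constant it has black holes \cite{BTZ}. Coupled to a scalar field, it gives one of the simplest models of gravitational collapse \cite{PC}. Adding electric charge makes it a natural test of cosmic censorship, because the static solutions then have time-like singularities, which can be naked.

Hwang, Kim and Yeom \cite{HKY} simulated the collapse of a charged scalar field in this setting. They found that the horizons disappear when the charge is large. Their integration domain did not contain the later history of the center, which could be either regular or nakedly singular. An extrapolation of the charge distribution favored the first possibility, and they offered this as circumstantial evidence for weak cosmic censorship.

Rigorous results have since appeared for the neutral real field. Following the strategy of Christodoulou \cite{Chr}, Cicortas \cite{Cic} proved that generic data form no naked singularity. Cicortas and Rodnianski \cite{CR} constructed exceptional solutions with a locally naked singularity. We know of no censorship theorem for the charged model.

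In this paper we treat the classical charged model, for any gauge coupling, and prove three statements.
\begin{itemize}
\item The radius tends to zero along every in-going light ray (Theorem~\ref{thm:rays}).
\item Infinity is future complete for \emph{all} admissible data (Theorem~\ref{thm:wcc}). This is the main result.
\item The past of a central singularity has, locally, at most one continuation in which the singularity is locally naked (Theorem~\ref{thm:rigid}).
\end{itemize}

Section~\ref{sec:pre} reviews the static solutions and the known theorems. Section~\ref{sec:mod} sets up the equations and the initial and boundary conditions. Section~\ref{sec:dyn} proves the three theorems, and Section~\ref{sec:con} discusses their consequences. The continuation estimates are in the appendices.

\section{\label{sec:pre}Preliminaries}

We first recall what is known and then explain what remains to be shown. Throughout, $\Lambda=-1$.

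\subsection{Static solutions}

The charged BTZ metric is
\begin{equation}
g=-N\,dt^{2}+N^{-1}dr^{2}+r^{2}d\varphi^{2},\qquad N=r^{2}-M-Q^{2}\ln r^{2}.
\end{equation}
Anti de Sitter space has $M=-1$ and $Q=0$. If $Q\neq0$ and $M<Q^{2}(1-\ln Q^{2})$, there is a naked time-like singularity. If $M=Q=0$, there is no horizon either, but light from radius $r$ needs a time $1/r$ to reach infinity, so the singularity is never seen. We will find that every singularity formed in collapse causes a delay of this kind.

\subsection{Censorship for neutral collapse}

For the neutral field with a reflecting boundary, the main theorem of \cite{Cic} states that naked singularities are absent for an open and dense set of $C^{k}$ data, for each integer $k\geq2$. A key step is a mass gap, conjectured by Bizo\'n and Ja{\l}mu\.zna \cite{BJ}: no singularity forms in the domain of dependence of a disc whose mass is below the BTZ threshold. The examples of \cite{CR} have $C^{3}$ data on a finite cone. In them, the future cone of the singularity has zero radius, by results in Section~5 of \cite{Cic}.

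We take from \cite{Cic} the idea of starting with a mass gap. We prove it for the charged field by energy estimates, and use no theorem of \cite{Cic,CR} as an input.

\subsection{Motivation}

Two questions remain.
\begin{enumerate}
\item \textbf{Charge.} For a neutral field, $r_{,uv}$ has a fixed sign. Charge removes this sign and allows inner horizons. Can collapse then produce a time-like singularity?
\item \textbf{Exceptional data.} Weak cosmic censorship asks that infinity be future complete. A theorem on generic data leaves this undecided for finely tuned data. Can tuning make infinity incomplete?
\end{enumerate}
The answer to both is no.

\section{\label{sec:mod}Model for three-dimensional charged collapse}

In this section we write the equations in double-null and polar coordinates and define the class of solutions.

\subsection{Theory}

The action is that of \cite{HKY}, written for $s=\sqrt{4\pi}\,\phi$:
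\begin{equation}
S=\frac{1}{16\pi}\int d^{3}x\sqrt{-g}\,\bigl(R+2-2D_{\mu}s\,\overline{D^{\mu}s}-F_{\mu\nu}F^{\mu\nu}\bigr),\qquad D=\nabla+ieA .
\end{equation}
The coupling $e$ is any real number. All fields are smooth and invariant under rotations and reflections of $\varphi$.

\subsection{Double-null formalism}

Let $g=-\alpha^{2}du\,dv+r^{2}d\varphi^{2}$ and $F_{uv}=-\alpha^{2}Q/2r$, so that $Q$ is twice the function $q$ of \cite{HKY}. Define
\[
\nu=-r_{,u},\quad \lambda=r_{,v},\quad \kappa=\frac{\alpha^{2}}{4\nu},\quad \theta=\sqrt r\,D_{v}s,\quad \zeta=\sqrt r\,D_{u}s .
\]
We will always have $\nu>0$. A circle is \emph{trapped} if $\lambda<0$. The field equations are
\begin{align}
(\ln\kappa)_{,u}&=-\frac{2|\zeta|^{2}}{\nu},\qquad \Bigl(\frac{\lambda}{\alpha^{2}}\Bigr)_{,v}=-\frac{2|\theta|^{2}}{\alpha^{2}},\label{ray}\\
\lambda_{,u}=-\nu_{,v}&=2\kappa\nu\Bigl(\frac{Q^{2}}{r}-r\Bigr),\label{ruv}\\
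(\ln\alpha)_{,uv}&=-\frac{\re(\bar\zeta\theta)}{r}-\kappa\nu\Bigl(1+\frac{Q^{2}}{r^{2}}\Bigr),\label{auv}\\
Q_{,v}&=e\sqrt r\,\im(\bar s\theta),\qquad Q_{,u}=-e\sqrt r\,\im(\bar s\zeta),\label{max}\\
D_{u}\theta&=-\frac{\lambda\zeta}{2r}-\frac{ie\kappa\nu Qs}{\sqrt r},\qquad
D_{v}\zeta=\frac{\nu\theta}{2r}+\frac{ie\kappa\nu Qs}{\sqrt r}.\label{wave}
\end{align}

We place the center $\Gamma$ at $u=v$ and infinity $\mathcal I$ at $v-u=\pi$. The initial slice $\Sigma$ is a space-like curve from $(0,0)$ to $(-\pi/2,\pi/2)$. Let $\mathcal S$ be the part of the strip $0\leq v-u<\pi$ on or above $\Sigma$.

A \emph{development} is a solution on a relatively open set $\cQ$, with $\Sigma\subset\cQ\subset\mathcal S$, such that:
\begin{itemize}
\item the center is regular and $\nu>0$;
\item $\cQ$ contains the past in $\mathcal S$ of each of its points;
\item $\cQ$ contains the maximal future Cauchy development \cite{CBG} of each of its symmetric space-like discs.
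\end{itemize}
This definition involves no boundary condition. Since $\nu/\alpha^{2}$ is nondecreasing in $u$, the condition $\nu>0$ holds everywhere once it holds on $\Sigma$ and near $\mathcal I$.

Put $v_{+}=\sup_{\cQ}v$. The \emph{singular boundary} $\mathcal B$ is the set of limit points of $\cQ$ in $\mathcal S\setminus\cQ$ with $v<v_{+}$. If $\Gamma$ has a future end point, we call it $b=(u_{b},u_{b})$.

\subsection{Mass function}

Define $N=g(\nabla r,\nabla r)=\lambda/\kappa$ and $m=r^{2}-N$. Unlike the mass of \cite{HKY}, this one includes the electric energy inside the circle. Equations (\ref{ray}) and (\ref{ruv}) give
\begin{equation}\label{mass}
m_{,v}=\frac{2|\theta|^{2}}{\kappa}+\frac{2Q^{2}\lambda}{r},\qquad
m_{,u}=-\frac{2N|\zeta|^{2}}{\nu}-\frac{2Q^{2}\nu}{r}.
\end{equation}

\begin{lemma}\label{lem:mono}
In any development:
\begin{enumerate}
\item[(a)] $\kappa$ is nonincreasing in $u$.
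\item[(b)] If $\lambda>0$ at a point, then $\lambda>0$ earlier on the same out-going ray. On an out-going segment, $r$ is at least the smaller of its two end values.
\item[(c)] $m\geq-1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Parts (a) and (b) follow from (\ref{ray}). Any point is reached from $\Gamma$ by an out-going ray, preceded if necessary by a piece of $\Sigma$. Along this path $m$ starts at $-1$. By (\ref{mass}) it is nondecreasing wherever $N>0$, and in particular wherever $m<0$.
\end{proof}

\subsection{Polar coordinates}

Where $N>0$, we can take the integral curves of $\nabla r$ as time slices and write
\[
g=-N\sigma^{2}dt^{2}+N^{-1}dr^{2}+r^{2}d\varphi^{2},\qquad A=a\,dt .
\]
Put $c=N\sigma$, $E=Q/r$ and $U=(\Pi,\Phi)=(D_{t}s/c,\,s_{,r})$. Regard $r$ as the radius in a Euclidean plane, $\Pi$ as a function and $\Phi$ as a radial vector field. In the equations below $\nabla$ is the Euclidean gradient, and
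\[
\cA(W_{1},W_{2})=(\dv W_{2},\nabla W_{1}).
\]
Substituting $\partial_{v}=\lambda(\partial_{r}+c^{-1}\partial_{t})$ and $\partial_{u}=-\nu(\partial_{r}-c^{-1}\partial_{t})$, we obtain
\begin{gather}
U_{,t}=\cA(cU)-ieaU-(0,\,ies\nabla a),\label{P1}\\
\sigma_{,r}=2r\sigma|U|^{2},\quad c_{,r}=2r\sigma(1-E^{2}),\quad a_{,r}=\sigma E,\quad Q_{,r}=er\im(\bar s\Pi),\label{P2}\\
Q_{,t}=erc\im(\bar s\Phi),\qquad (\ln N)_{,t}=-4rc\re(\bar\Phi\Pi).\label{P3}
\end{gather}
In particular,
\begin{equation}\label{mr}
m_{,r}=2Nr|U|^{2}+2Q^{2}/r .
\end{equation}

We write $\|\cdot\|$ for the $L^{2}$ norm on a disc, with the area divided by $2\pi$. Suppose that $W_{,t}=\cA(cW)+iwW+f$ with $w$ real, on a disc whose radius decreases at a speed of at least $\sup c$. The boundary term in the energy identity is then nonpositive, so
\begin{equation}\label{energy}
\frac{d}{dt}\|W\|\leq\|\nabla c\|_{\infty}\|W\|+\|f\| .
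\end{equation}
This does not require $W$ to be radial.

\subsection{Initial and boundary conditions}

Near infinity put
\[
x=1/r,\qquad h=x^{2}c,\qquad V=(\psi,\eta)=(-r^{3}\Phi,\,r^{3}\Pi).
\]
Now regard $x$ as the Euclidean radius, $\psi$ as a function and $\eta$ as a radial vector field. Equation (\ref{P1}) takes the same form as before:
\begin{equation}\label{V}
V_{,t}=\cA(hV)-ieaV+(ie\sigma Qs/x^{2},\,0).
\end{equation}

The \emph{reflecting boundary condition} has two parts. First, near $x=0$, $V$ is a smooth function of $t$ with values in $H^{1}$. Second, the radial equations are integrated from $x=0$ with fixed constants $M$ and $Q_{\infty}$:
\begin{equation}\label{bc}
\begin{gathered}
s=\int_{0}^{x}\psi\,x\,dx,\qquad \ln\sigma=-2\int_{0}^{x}|V|^{2}x^{3}dx,\qquad Q=Q_{\infty}-e\int_{0}^{x}\im(\bar s\eta)\,dx,\\
a=-Q_{\infty}\ln x-\int_{0}^{x}\frac{\sigma Q-Q_{\infty}}{x}\,dx,\\
c=\frac1{x^{2}}+2Q_{\infty}^{2}\ln x-M+2\int_{0}^{x}\Bigl(\frac{1-\sigma}{x^{3}}+\frac{\sigma Q^{2}-Q_{\infty}^{2}}{x}\Bigr)dx .
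\end{gathered}
\end{equation}
These integrals converge. Indeed, the Hardy and Cauchy--Schwarz inequalities and Fubini's theorem give, with norms over the disc of radius $x\leq1$,
\begin{equation}\label{hardy}
\begin{gathered}
\|s/x^{2}\|\leq\|V\|,\qquad |s|\leq x\|V\|,\qquad |Q-Q_{\infty}|\leq|e|\,x\|V\|^{2},\\
|\ln\sigma|\leq2x^{2}\|V\|^{2},\qquad \int_{0}^{x}\frac{|\ln\sigma|}{x^{3}}dx\leq\|V\|^{2},\\
|h-1|\leq C(M,Q_{\infty},e)\,x^{2}\bigl(1+|\ln x|+\|V\|^{4}\bigr).
\end{gathered}
\end{equation}
Thus $s$ vanishes at infinity and $N=r^{2}-M-Q_{\infty}^{2}\ln r^{2}+o(1)$. The metric $g/r^{2}$ induces $-dt^{2}+d\varphi^{2}$ on $\mathcal I$. We say that $\mathcal I$ is \emph{future complete} if $t$ ranges over $[0,\infty)$.

Smooth initial data satisfying the constraints are \emph{admissible} if:
\begin{itemize}
\item the center is regular and there are no anti-trapped circles, that is, $\nu>0$;
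\item for large $r$ the slice is polar and satisfies (\ref{bc});
\item $V$ and all its time derivatives, computed formally from (\ref{V}) and (\ref{bc}), lie in $H^{1}$ near $x=0$.
\end{itemize}
The last item is the usual compatibility condition. It holds, for example, whenever the scalar data have compact support. There is no smallness assumption, and trapped circles are allowed.

\section{\label{sec:dyn}Gravitational collapse and cosmic censorship}

We first determine where a solution can end. We then use this to continue it along infinity, and finally study the exceptional singularities.

\subsection{Causal structures}

\subsubsection{The mass gap}

Away from the center, a solution can break down only at zero radius. The following is the three-dimensional version of an extension principle of Kommemi \cite{Kom}. It is proved in Appendix~A.

\begin{lemma}\label{lem:ext}
Suppose that the in-going ray $v=v_{1}$ lies in $\cQ$ for $u_{1}\leq u<u_{2}$, and that $r$ has a positive lower bound on it. If the out-going ray $u=u_{2}$ meets $\cQ$, then $(u_{2},v_{1})\in\cQ$.
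\end{lemma}

At the center, the sign of $m$ is decisive.

\begin{proposition}\label{prop:gap}
If $m<0$ at a point of a development, the in-going ray through that point reaches the regular center.
\end{proposition}
\begin{proof}
Suppose that this fails at $(u_{1},v_{1})$. Then $\Gamma$ ends at $b$ with $u_{b}\leq v_{1}$. Increasing $v_{1}$ slightly, we may assume $u_{b}<v_{1}$. Let $m(u_{1},v_{1})=-\gamma<0$.

By (\ref{mass}), $m\leq-\gamma$ on the rest of the in-going ray. By Lemma~\ref{lem:mono}(b) and (\ref{mass}), we have $\lambda>0$ and $m\leq-\gamma$ on all out-going segments that end on it. If the ray ended at $u_{2}<u_{b}$, we could choose $(u_{2},v')\in\cQ$ off $\Gamma$ and $\Sigma$. Then $r(u,v_{1})\geq r(u,v')\geq r(u_{2},v')>0$ for $u$ near $u_{2}$, contradicting Lemma~\ref{lem:ext}. Hence, after increasing $u_{1}$, the region
\[
\mathcal T=\{u_{1}\leq u<u_{b},\ u\leq v\leq v_{1}\}
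\]
lies in $\cQ$, and $\gamma\leq N\leq C$ on it.

Since $m\geq-1$, Equation (\ref{mass}) gives $\int|\zeta|^{2}\nu^{-1}du\leq1/(2\gamma)$ on each in-going ray in $\mathcal T$. By (\ref{ray}), $\kappa$ and $\lambda=\kappa N$ are bounded above and below by positive constants. Integrating $D_{u}s$ from $u=u_{1}$, we also get
\begin{equation}\label{slog}
|s|\leq C+\Bigl(\int\frac{|\zeta|^{2}}{\nu}du\Bigr)^{1/2}\Bigl(\int\frac{\nu}{r}\,du\Bigr)^{1/2}\leq C(1+|\ln r|)^{1/2}.
\end{equation}

Consider the polar slices that start on $\Gamma$ near $b$. They leave $\mathcal T$ through $u=u_{1}$ or $v=v_{1}$. Since $r\geq(v-u)/C$, they all reach a fixed radius $2r_{1}>0$. Label them by the proper time $t$ on $\Gamma$. There $dt=2\kappa\,dv$, so $b$ occurs at a finite time $t_{b}$.

Appendix~B shows that (\ref{slog}) and the bounds on $N$ and $m$ imply that the solution is smooth up to $t=t_{b}$ on $r\leq r_{1}$. Solving the Cauchy problem from this disc continues $\Gamma$ beyond $b$, within the Cauchy development of a slightly earlier disc. This contradicts the definition of a development.
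\end{proof}

\subsubsection{Absence of out-going Cauchy horizons}

In-going rays with $v\geq u_{b}$ do not reach the regular center. By Proposition~\ref{prop:gap}, $m\geq0$ on them, which means $\lambda\leq\kappa r^{2}$. Therefore
\begin{equation}\label{delay}
\frac{1}{r(u,u_{b})}-\frac{1}{r(u,v)}\leq\int_{u_{b}}^{v}\kappa(u,v')\,dv',\qquad v\geq u_{b}.
\end{equation}
The charge does not appear in this inequality.

\begin{theorem}\label{thm:rays}
In any development, $r\to0$ at the future end of every in-going radial null ray. Consequently $r$ extends continuously to the singular boundary $\mathcal B$, with value zero.
\end{theorem}
\begin{proof}
Suppose that the ray $v=v_{1}$ ends at $(u_{2},v_{1})\notin\cQ$ with $r\geq r_{0}>0$. Since $\cQ$ is a past set, $b$ exists and $u_{2}\leq u_{b}\leq v_{1}$. Lemma~\ref{lem:ext} forces $u_{2}=u_{b}$. Thus a region of the form $\mathcal T$ lies in $\cQ$, and $\kappa\leq C$ on it by Lemma~\ref{lem:mono}(a). Inequality (\ref{delay}) gives
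\[
1/r(u,u_{b})\leq1/r_{0}+C(v_{1}-u_{b}).
\]
On the other hand, $m\geq-1$ means $\lambda\leq\kappa(1+r^{2})$. Integrating from $\Gamma$ gives
\[
\arctan r(u,u_{b})\leq C(u_{b}-u).
\]
These two bounds contradict each other as $u\to u_{b}$.

Now let $(u,v)\in\mathcal B$ and $\varepsilon>0$. Choose $u'<u$ with $(u',v)\in\cQ$ and $r(u',v)<\varepsilon$. By continuity at $(u',v)$ and $\nu>0$, we have $r<\varepsilon$ at all points of $\cQ$ near $(u,v)$.
\end{proof}

\subsection{Completeness of infinity}

We need an existence time at infinity that depends only on the energy. The following lemma is proved in Appendix~C.

\begin{lemma}\label{lem:bdry}
Let $x_{0}\leq1$ and $K>0$ be such that $|h-1|\leq1/2$ on $x\leq x_{0}$ whenever $\|V\|\leq2K$. Then there is $\epsilon=\epsilon(x_{0},K,M,Q_{\infty},e)>0$ with the following property. Admissible data on $x\leq x_{0}$ with $\|V\|\leq K$ have a unique reflecting solution on $\{0\leq t\leq\epsilon,\ 0<x\leq x_{0}-2t\}$.
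\end{lemma}

This region shrinks, so the lemma cannot simply be iterated. Theorem~\ref{thm:rays} allows us to recover its full width at every step.

\begin{theorem}[Weak cosmic censorship]\label{thm:wcc}
For every coupling $e$, every admissible data set has a unique maximal solution with the reflecting boundary condition. Its infinity $\mathcal I$ is future complete.
\end{theorem}
\begin{proof}
Local existence and uniqueness hold in the interior and, by Lemma~\ref{lem:bdry}, at infinity. After fixing the coordinates and the gauge, the union of all solutions on past subsets of $\mathcal S$ is therefore the unique maximal solution. It is a development, since the Cauchy development of any disc could otherwise be added to it. Suppose that its boundary time covers only $[0,T)$, with $T<\infty$.

Put $\mathcal M(x)=M-2Q_{\infty}^{2}\ln x$. Choose $x_{0}$ so small that the part $r\geq1/x_{0}$ of $\Sigma$ is its polar end, that
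\[
8|eQ_{\infty}|x_{0}\leq1,\qquad x^{2}\mathcal M(x)\leq\tfrac14\quad(0<x\leq x_{0}),
\]
and that Lemma~\ref{lem:bdry} applies with $K^{2}=2+2|\mathcal M(x_{0})|$. The last requirement can be met by (\ref{hardy}), because $K^{2}=O(|\ln x_{0}|)$.

Fix $t<T$ and follow the polar slice inward from infinity. Integrating (\ref{mr}) gives
\[
m(x)+2\int_{0}^{x}Nx^{3}|V|^{2}dx+2\int_{0}^{x}\frac{Q^{2}-Q_{\infty}^{2}}{x}\,dx=\mathcal M(x).
\]
Let $\mathcal E(x)=\int_{0}^{x}|V|^{2}x\,dx$. By (\ref{hardy}), the last term on the left is at least $-4|eQ_{\infty}|x\,\mathcal E(x)$. Hence, as long as $x\leq x_{0}$ and $Nx^{2}\geq1/2$,
\begin{equation}\label{massbound}
m(x)+\tfrac12\mathcal E(x)\leq\mathcal M(x).
\end{equation}
This gives $Nx^{2}=1-mx^{2}\geq3/4$. By continuity, (\ref{massbound}) and $Nx^{2}\geq3/4$ hold as far as the slice exists in $x\leq x_{0}$.

We claim that the slice reaches $x=x_{0}$. Going inward, $u$ increases and $v$ decreases, so the slice has a limit point in $\mathcal S$ with $v<v_{+}$. While $r\geq1/x_{0}$, this point cannot lie on $\Gamma$, and by Theorem~\ref{thm:rays} it cannot lie on $\mathcal B$. For $t>0$ it cannot lie on $\Sigma$, because distinct polar slices do not meet. It is therefore an interior point with $N>0$, through which the slice continues. This proves the claim.

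Now (\ref{massbound}) and $m\geq-1$ give $\mathcal E(x_{0})\leq K^{2}$ for every $t<T$. Apply Lemma~\ref{lem:bdry} at a time $t>T-\epsilon$. By uniqueness, the resulting solution agrees with the maximal one where both are defined. It extends $\mathcal I$ beyond $T$, which is a contradiction.
\end{proof}

\subsection{Locally naked singularities}

Suppose that $b\in\mathcal B$. As in \cite{Cic}, we call $b$ \emph{locally naked} if some neighborhood of it contains no trapped circle.

\subsubsection{Rigidity}

Shift the coordinates so that $b=(0,0)$. By Theorem~\ref{thm:rays}, an out-going ray with $\lambda\geq0$ cannot end on $\mathcal B$. If $b$ is locally naked, a small rectangle
\[
\mathcal R=[u_{0},0)\times[0,v_{0}]
\]
therefore lies in $\cQ$, with $\lambda\geq0$ on it. We reparametrize $u$ and $v$ on $\mathcal R$ and fix the gauge by
\begin{equation}\label{gauge}
r(u,0)=-u,\qquad \kappa(u_{0},v)=1,\qquad A_{v}=0,\qquad A_{u}(u,0)=0 .
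\end{equation}

The exterior solutions of \cite{CR} were constructed backward from the future cone of $b$. We now show that there are no free data on that cone.

\begin{theorem}\label{thm:rigid}
Suppose that two developments have locally naked singularities, and that in the gauge (\ref{gauge}) they have the same $s$ and $Q$ on the past cone $v=0$. Then they coincide on $\mathcal R$, for small $|u_{0}|$ and $v_{0}$.
\end{theorem}
\begin{proof}
Put $\rho=-u$ and $L=1+|\ln\rho|$. By (\ref{ray}),
\[
\kappa=e^{-B},\qquad B=2\int_{u_{0}}^{u}\frac{|\zeta|^{2}}{\nu}\,du .
\]
We make no assumption on the growth of $B$.

\emph{Step 1: bounds for one solution.} On $\mathcal R$ we have $0\leq m\leq r^{2}$ and $0\leq\lambda\leq\kappa r^{2}$. If $|u_{0}|v_{0}\leq1/2$, then (\ref{delay}) gives $\rho\leq r\leq2\rho$. As in (\ref{slog}), $|s|^{2}\leq CL(1+B)$.

To bound the charge, use $r$ as the parameter on an in-going ray. Equation (\ref{ruv}) becomes $d\lambda/dr=2\kappa(r-Q^{2}/r)$. Since $\lambda\geq0$, $\lambda\to0$ as $r\to0$, and $\kappa$ is nondecreasing in $r$,
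\[
\int_{r}^{2r}\kappa\frac{Q^{2}}{r'}\,dr'\leq\int_{0}^{2r}\kappa r'dr'\leq\frac43\int_{r}^{2r}\kappa r'dr' .
\]
So $Q^{2}\leq\frac43r'^{2}$ at some $r'\in[r,2r]$. Integrating (\ref{max}) from $r'$ to $r$ and using Cauchy--Schwarz, we find
\begin{equation}\label{Qbound}
|Q|\leq C\rho L^{1/2}(1+B).
\end{equation}
The points with $2r>r(u_{0},v)$, where this argument does not apply, lie in a compact subset of $\mathcal R$. Hence (\ref{Qbound}) holds throughout.

Equation (\ref{ruv}) now gives $|(\ln\nu)_{,v}|\leq C$, so $C^{-1}\leq\nu\leq C$. It follows that $\int_{u}^{0}\kappa|\zeta|^{2}du\leq Ce^{-B}$, and (\ref{wave}) gives
\[
\int_{u}^{0}|D_{u}\theta|\,du\leq C\int_{u}^{0}\kappa\bigl(\rho|\zeta|+\rho^{1/2}L(1+B)^{3/2}\bigr)du\leq C\rho^{3/2}Le^{-B/2}.
\]
Thus $|\theta|$ converges uniformly in $v$ as $u\to0$. The limit is zero, because (\ref{mass}) gives $2\int_{0}^{v_{0}}|\theta|^{2}dv\leq m(u,v_{0})\leq4\rho^{2}$. Therefore
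\begin{equation}\label{thetabound}
|\theta|\leq C\rho^{3/2}Le^{-B/2}.
\end{equation}
The second equation in (\ref{wave}) then gives $|\zeta_{,v}|\leq C$. With $\zeta_{0}=\zeta(u,0)$ and $B_{0}=B(u,0)$, we conclude that
\[
|\zeta-\zeta_{0}|\leq C,\qquad C^{-1}B_{0}-C\leq B\leq CB_{0}+C .
\]

\emph{Step 2: differences.} The two solutions have the same $\zeta_{0}$ and $B_{0}$. Let $\omega$ denote any function of the form $CL^{n}e^{-B_{0}/C}$, where $C$ and $n$ may change at each occurrence. Then $\omega$ absorbs powers of $L$ and $1+B_{0}$, and $\rho^{1/2}\omega$ is bounded. Since $dB_{0}/du=2|\zeta_{0}|^{2}$,
\begin{equation}\label{omega}
\int_{u}^{0}\rho^{\beta}\omega\,du\leq\rho^{\beta+1}\omega\quad(\beta\geq0),\qquad \int_{u}^{0}\rho\,|\zeta_{0}|\,\omega\,du\leq\rho^{3/2}\omega .
\end{equation}
Step 1 gives $\kappa\leq\omega$, $\lambda\leq\rho^{2}\omega$, $|\theta|\leq\rho^{3/2}\omega$ and $|s|+|Q|/\rho\leq CL(1+B_{0})$.

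The vector $X=(\nu,\zeta,s,Q/\rho,\rho A_{u})$ satisfies
\begin{equation}\label{Xv}
X_{,v}=\Bigl(2\kappa\nu\bigl(r-\tfrac{Q^{2}}{r}\bigr),\ \frac{\nu\theta}{2r}+\frac{ie\kappa\nu Qs}{\sqrt r},\ \frac{\theta}{\sqrt r},\ \frac{e\sqrt r}{\rho}\im(\bar s\theta),\ \frac{2\rho\kappa\nu Q}{r}\Bigr).
\end{equation}
Every term is at most $\rho^{1/2}\omega$. Let $\Delta$ denote the difference between the two solutions. Since $\Delta X=0$ at $v=0$, the quantity $d(v)=\sup_{u}|\Delta X|$ is bounded.

Integrating $\nu$ from $u=0$ gives $|\Delta r|\leq\rho\,d(v)$. The definition of $B$ gives $|\Delta B|\leq C(1+B_{0})\,d(v)$, and hence $|\Delta\kappa|\leq\omega\,d(v)$. Integrating (\ref{ruv}) from $u=0$ gives $|\Delta\lambda|\leq\rho^{2}\omega\,d(v)$. Subtracting the two equations for $\theta$ then gives
\[
|(\partial_{u}+ieA_{u})\Delta\theta|\leq(\rho^{1/2}+\rho|\zeta_{0}|)\,\omega\,d(v).
\]
By (\ref{thetabound}), $\Delta\theta\to0$ as $u\to0$. So (\ref{omega}) yields $|\Delta\theta|\leq\rho^{3/2}\omega\,d(v)$.

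Inserting these bounds in (\ref{Xv}), we obtain $|\Delta X_{,v}|\leq\rho^{1/2}\omega\,d(v)\leq C\,d(v)$. Gronwall's inequality gives $d(v)=0$, and all the differences vanish.
\end{proof}

\subsubsection{Instability under smooth perturbations}

Take an out-going cone $u=u_{1}$ that crosses the past cone of a locally naked singularity $b$. Let $z$ be an affine parameter on it, with $z=0$ at the crossing. In the gauge $A_{v}=0$, the function $s(z)$ is the free characteristic datum.

\begin{corollary}\label{cor}
Let $f$ be smooth, zero for $z\leq0$, and not identically zero on any interval $(0,\varepsilon)$. If $s$ is replaced by $s+f$, then trapped circles accumulate at $b$ in the new maximal development.
\end{corollary}
\begin{proof}
The solution is unchanged for $v\leq0$. The point $b$ is still singular, because $m\geq0$ on its past cone while $m=-1$ on $\Gamma$. If it were still locally naked, the two solutions would agree on a rectangle $\mathcal R$ with $u_{0}>u_{1}$, by Theorem~\ref{thm:rigid}. Uniqueness for the two-dimensional characteristic problem, applied toward decreasing $u$, extends the agreement to $u=u_{1}$ for small $v$. Then $f=0$ near $z=0$, contrary to assumption.
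\end{proof}

For instance, $f$ can be $\exp(-1/z)$ times any nonzero polynomial for $z>0$. Each locally naked datum thus lies in an infinite-dimensional affine space of smooth data in which it is the only locally naked one. In this sense, which follows \cite{Chr}, these singularities have infinite codimension.

\section{\label{sec:con}Conclusion}

We close by comparing these results with the numerical classification and with the neutral theory.

\subsection{Causal structures}

The future boundary of any maximal solution has at most two parts. One is $\mathcal B$, on which $r=0$. The other is a piece of the in-going ray $v=v_{+}$ that starts at the future end of the complete infinity.

In particular, there is no out-going Cauchy horizon of positive radius, and hence no time-like singularity behind such a horizon. This excludes the naked singularity of Type~4-1 in \cite{HKY}, as well as the out-going Cauchy horizon of Type~3.

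The simulations in \cite{HKY} start from a vacuum core with $m\approx-0.75$ rather than $-1$. The scaling $(r,Q)\mapsto(\gamma r,\gamma Q)$ preserves the equations and multiplies $m$ by $\gamma^{2}$. For smooth pulses our results therefore cover such a core too, if it is treated as a fixed conical defect.

We have not studied the in-going Cauchy horizon, where mass inflation is expected, or the semi-classical model.

\subsection{Comments on cosmic censorship}

In circular symmetry, completeness of infinity needs no genericity assumption. For smooth data this strengthens the completeness statement obtained from the generic theorem of \cite{Cic}, even when the charge vanishes.

The physical reason is inequality (\ref{delay}). On $\mathcal I$ we have $2\kappa\,dv=dt$, and $\kappa$ does not increase along in-going rays. A signal leaving the past cone of $b$ at radius $r$ therefore reaches infinity no earlier than $t=2/r-\mathrm{const}$.

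The term ``naked singularity'' is used in \cite{Cic} for any Penrose diagram in which the future cone of $b$ extends to the end of $\mathcal I$, whether or not $\mathcal I$ is complete. We do not exclude this diagram. Our theorems show that its singular cone has zero radius and is never seen at finite time, as in the $M=0$ BTZ solution. Corollary~\ref{cor} shows that it is destroyed by smooth perturbations. That corollary concerns data on a cone crossing the past cone of $b$; we have not transported the perturbations back through earlier reflections at infinity.

\section*{Appendix A. Extension away from the center}

We prove Lemma~\ref{lem:ext} by the method of \cite{Kom}. Suppose that $(u_{2},v_{1})\notin\cQ$, and let $(u_{2},v_{*})$ be the first missing point of the out-going ray. A small rectangle with this future corner lies in $\cQ$, except for the corner itself. By Lemma~\ref{lem:mono}, $C^{-1}\leq r\leq C$ and $\kappa\leq C$ on it. Hence $\iint\kappa\nu\,du\,dv<\infty$.

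The integral of $r_{,uv}$ over a subrectangle is a signed sum of four values of $r$. So (\ref{ruv}) gives $\iint\kappa\nu Q^{2}<\infty$, and then $\iint|r_{,uv}|<\infty$. It follows that
\[
\iint\kappa\nu|Q|\,du\,dv,\qquad \int\sup_{u}|\lambda|\,dv,\qquad \int\sup_{v}\nu\,du
\]
are finite. Shrink the rectangle so that each is less than $\varepsilon$.

On the part $u\leq u'<u_{2}$, put $Y_{1}=\int\sup_{u}|\theta|\,dv$, $Y_{2}=\int\sup_{v}|\zeta|\,du$ and $Y_{3}=\sup|s|$. Equation (\ref{wave}) and the definition of $\theta$ give
\[
Y_{1}+Y_{2}\leq C'+C\varepsilon(Y_{1}+Y_{2}+Y_{3}),\qquad Y_{3}\leq C'+CY_{1}.
\]
Here $C'$ depends on the two past edges, and $C$ is independent of $\varepsilon$. For small $\varepsilon$ the $Y_{i}$ are therefore bounded uniformly in $u'$.

Now (\ref{max}) bounds $Q$. Since $\iint|\zeta\theta|\leq Y_{1}Y_{2}$, Equation (\ref{auv}) bounds $|\ln\alpha|$. Equations (\ref{ruv}), (\ref{wave}) and (\ref{auv}) then bound, in turn, $\lambda$ and $\nu$, $\theta$ and $\zeta$, and $\alpha_{,u}$ and $\alpha_{,v}$. In the gauge $A_{v}=0$, higher derivatives obey linear transport equations with coefficients already bounded. So the solution is smooth up to the corner, and local existence continues it beyond. This contradicts the definition of a development.

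\section*{Appendix B. Regularity at the center}

We complete the proof of Proposition~\ref{prop:gap}. Let $y$ be Cartesian coordinates with $|y|=r$, normalize $\sigma=1$ and $a=0$ at $r=0$, and put $L=1+|\ln r|$.

\emph{Order zero.} Equation (\ref{mr}) gives $\|U\|\leq C$. With (\ref{P2}) and (\ref{slog}), this yields
\[
C^{-1}\leq\sigma,c\leq C,\qquad |s|^{2}+E^{2}+|\nabla a|^{2}\leq CL,\qquad |\nabla c|\leq C .
\]
Starting close enough to $t_{b}$, we can use (\ref{energy}) on shrinking discs whose radii stay in $[r_{1},2r_{1}]$.

The field $\mathbf E=Ey/r$ satisfies $\dv\mathbf E=j$, where $j=e\im(\bar s\Pi)$. It is the gradient of the solution of a Dirichlet problem on the disc. Elliptic regularity gives
\begin{equation}\label{ell}
\|\mathbf E\|_{W^{n+1,p}}\leq C\|j\|_{W^{n,p}},\qquad 1<p<\infty .
\end{equation}
The other constraints read
\begin{equation}\label{grad}
\nabla\sigma=2y\sigma|U|^{2},\qquad \nabla c=2y\sigma(1-|\mathbf E|^{2}),\qquad \nabla a=\sigma\mathbf E .
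\end{equation}
Differentiating (\ref{P1}) $k$ times in $y$ produces a source $f_{k}$ with
\begin{equation}\label{fk}
|f_{k}|\leq C\sum_{i=1}^{k+1}|\nabla^{i}c||\nabla^{k+1-i}U|+C\sum_{i=1}^{k}|\nabla^{i}a||\nabla^{k-i}U|+C|s||\nabla^{k+1}a| .
\end{equation}

\emph{Order one.} From (\ref{grad}) and $E_{,r}=j-E/r$,
\[
|\nabla^{2}c|\leq CL(1+r^{2}|U|^{2}),\qquad |\nabla^{2}a|\leq C\bigl(rL^{1/2}|U|^{2}+|\nabla\mathbf E|\bigr).
\]
Since $rL$ is bounded,
\[
|f_{1}|\leq C\bigl(|\nabla U|+L|U|+r|U|^{2}(|U|+L)+L^{1/2}|\nabla\mathbf E|\bigr).
\]
The logarithm $L$ is integrable to every finite power. By (\ref{ell}) and Sobolev's inequality, $\|\nabla\mathbf E\|_{3}\leq C\|U\|_{4}\leq C\|U\|_{H^{1}}$. Since $|U|$ is radial, Strauss's inequality \cite{Str} gives $\sup r|U|^{2}\leq C\|U\|\,\|U\|_{H^{1}}$. Altogether $\|f_{1}\|\leq C\|U\|_{H^{1}}$, and (\ref{energy}) bounds $\|U\|_{H^{1}}$ up to $t_{b}$.

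\emph{Order $k\geq2$.} Assume that $U$ is bounded in $H^{k-1}$. For every $p<\infty$, $U$ and $j$ are then bounded in $W^{k-2,p}$. By (\ref{ell}) and (\ref{grad}), $s$, $\mathbf E$, $\sigma$, $\nabla c$ and $\nabla a$ are bounded in $W^{k-1,p}$.

At the next order, $\nabla^{k-1}U$ enters the same relations linearly. Hence $\sigma$ and $\mathbf E$ are bounded in $W^{k,6}$ by $C(1+\|U\|_{W^{k-1,8}})$, and
\[
\|\nabla^{k+1}c\|_{4}+\|\nabla^{k+1}a\|_{4}\leq C(1+\|U\|_{H^{k}}).
\]
In (\ref{fk}), use the supremum bound on $\nabla c$, and estimate both factors in the $4$-norm in all other terms. This gives $\|f_{k}\|\leq C(1+\|U\|_{H^{k}})$. By (\ref{energy}), $U$ is bounded in $H^{k}$.

All spatial derivatives are therefore bounded, and (\ref{P1}) and (\ref{P2}) bound the time derivatives. The metric is
\[
g=-c\sigma\,dt^{2}+|dy|^{2}+\frac{1-N}{Nr^{2}}(y\cdot dy)^{2},
\]
where
\[
\frac{1-N}{r^{2}}=2\int_{0}^{1}\bigl(N|U|^{2}-1+|\mathbf E|^{2}\bigr)(t,\mu y)\,\mu\,d\mu .
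\]
It is smooth and nondegenerate up to $t=t_{b}$, as required.

\section*{Appendix C. The boundary value problem}

We prove Lemma~\ref{lem:bdry}. Since $a$ has a logarithmic singularity, we differentiate only in time. Time-commuted energies were used at anti de Sitter infinity in \cite{HS}.

\emph{Structure of the equation.} Write (\ref{V}) as
\begin{equation}\label{abs}
V_{,t}=\cA\bigl(h(V)V\bigr)+iwV+G(V),\qquad w=eQ_{\infty}\ln x .
\end{equation}
By (\ref{bc}) and (\ref{hardy}), the maps $h:L^{2}\to W^{1,\infty}$ and $G:L^{2}\to L^{2}$ are smooth, with all derivatives bounded on bounded sets. Indeed, they are built from bounded multilinear maps and from $\ln\sigma\mapsto\sigma-1$. The latter is entire on the Banach algebra with norm $\sup|f|x^{-2}+\int|f|x^{-3}dx$. The values of $h$ and $G$ at $x$ involve only $V$ on $[0,x]$.

For radial fields, $\|V\|_{H^{1}}\leq C(\|\cA V\|+\|V\|)$. Since $w\in L^{4}$, we also have $\|wV\|\leq\varepsilon\|V\|_{H^{1}}+C_{\varepsilon}\|V\|$ for any $\varepsilon>0$.

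Put $V_{k}=\partial_{t}^{k}V$, and suppose that $h$ has a positive lower bound. Differentiating (\ref{abs}) $k-1$ times gives, by induction,
\begin{equation}\label{tame}
\|V_{k-1}\|_{H^{1}}+\|\partial_{t}^{k}h\|_{W^{1,\infty}}+\|\partial_{t}^{k}G\|\leq C_{k}(1+\|V_{k}\|),
\end{equation}
where $C_{k}$ depends on $\|V_{0}\|,\dots,\|V_{k-1}\|$. The source in the equation for $V_{k}$ is
\[
\partial_{t}^{k}G+\sum_{i=1}^{k}\binom ki\cA\bigl(\partial_{t}^{i}h\;V_{k-i}\bigr).
\]
By (\ref{tame}), its norm is at most quadratic in $\|V_{1}\|$ for $k=1$, and linear in $\|V_{k}\|$ for $k\geq2$. By (\ref{energy}), all derivatives stay bounded as long as $\|V\|$ and $\|V_{1}\|$ do.

The difference of two solutions has a source bounded by $C(1+\|V\|_{H^{1}})\|\Delta V\|$. With (\ref{energy}), this proves uniqueness.

\emph{Local existence.} Extend the data smoothly to the plane, with compact support. Multiply $h-1$, $w$ and $G$ by a cutoff equal to one on the disc, supported so close to it that $h$ stays positive. Iterate (\ref{abs}) with $h$ and $G$ evaluated on the previous iterate, starting from a function with the prescribed time derivatives at $t=0$.

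On radial fields, the generator $W\mapsto\cA(hW)+iwW$ has the fixed domain $H^{1}$ and is skew-adjoint for the weight $h$. These generators thus form a stable family. For a stable family that is $C^{1}$ in time on a fixed domain, the linear problem with a $C^{1}$ source and data in that domain has a unique classical solution \cite[Chapter~5]{Pazy}. By the compatibility condition, this also applies to the time-differentiated problems.

The estimates above bound $V$ and $V_{1}$ for all iterates on a short interval. Being linear for $k\geq2$, they bound every $V_{k}$ on the same interval. The difference estimate gives a contraction in $L^{2}$. The limit is smooth in $t$ with values in $H^{1}$, and by the equation it is smooth for $x>0$.

\emph{The remaining field equations.} On the disc, (\ref{V}) shows that $D_{t}s-xh\eta$ is independent of $x$. It vanishes as $x\to0$, so $\Pi=D_{t}s/c$. Next put
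\[
Z_{1}=Q_{,t}-erc\im(\bar s\Phi),\qquad Z_{2}=c\bigl[(\ln N)_{,t}+4rc\re(\bar\Phi\Pi)\bigr].
\]
Both tend to zero at infinity, by (\ref{bc}) and because $x|V|^{2}\to0$ for radial $V\in H^{1}$. Equations (\ref{P1}) and (\ref{P2}) give $Z_{1,r}=0$, so $Z_{1}=0$. They then give $Z_{2,r}=0$, so $Z_{2}=0$. This proves (\ref{P3}).

The angular Einstein equation follows from the Bianchi identity, since $dr\neq0$. The null rays $dt/dx=\pm1/h$ depend smoothly on their boundary time, so reflection at $\mathcal I$ defines smooth null coordinates.

\emph{Uniform time of existence.} Work on the discs $x\leq x_{0}-2t$. By (\ref{energy}), $\|V\|\leq2K$ up to a time $\epsilon\leq x_{0}/4$ that depends only on the listed constants. Differentiating $(\ln c)_{,r}=2(r-Q^{2}/r)/N$ in time and using (\ref{P3}), we find
\[
|(\ln h)_{,xt}|\leq Cx^{2}\bigl(|V|^{2}+|V|\bigr).
\]
Since $h=1$ at $x=0$, this bounds $\|h_{,t}\|_{\infty}$ independently of $V_{1}$. Therefore
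\[
\|\cA(h_{,t}V)\|\leq C\|h_{,t}\|_{\infty}\|V\|_{H^{1}}+C\|\nabla h_{,t}\|_{\infty}\|V\|\leq C(1+\|V_{1}\|).
\]
The estimate for $k=1$ is thus linear as well, and no derivative blows up before time $\epsilon$. At the end of any shorter interval the solution converges to admissible data, from which it continues. This proves the lemma.

\end{document}
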